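\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\bbp}{\mathbb{P}}
\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\bbf}{\mathbb{F}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Bohr}{Bohr}
\DeclareMathOperator{\df}{def}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Three-term equations with arbitrary coefficients]{Kelley--Meka bounds for three-term equations with arbitrary coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the theorem of Kelley and Meka to all translation-invariant equations in three variables, with a bound independent of the coefficients. If $T_1,T_2,T_3$ are automorphisms of a finite abelian group $G$ with sum zero, and $A\subseteq G$ has only trivial solutions to $T_1a_1+T_2a_2+T_3a_3=0$, then $\abs{A}\leq \exp(-(\log\abs{G})^{1/5-o(1)})\abs{G}$.

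In $\{1,\ldots,N\}$ the exponent $1/5$ holds for integer coefficients as large as $\exp((\log N)^{3/5})$. For bounded coefficients, and so for three-term progressions, the exponent is $1/4$. In grids of high dimension the method gives a saving whose exponent is optimal up to a logarithmic factor.
\end{abstract}

\maketitle

Let $c_1,c_2,c_3$ be non-zero integers with sum zero. How large can $A\subseteq\{1,\ldots,N\}$ be if the equation
\begin{equation}\label{eq-int}
c_1a_1+c_2a_2+c_3a_3=0
\end{equation}
has only trivial solutions in $A$, namely those with $a_1=a_2=a_3$? The choice $(1,1,-2)$ is the problem of three-term arithmetic progressions. Here Kelley and Meka \cite{KM} proved that $\abs{A}\leq N\exp(-c(\log N)^{1/12})$, and Bloom and Sisask \cite{BS1} recast the proof in terms of Bohr sets. The exponent $1/12$ was raised to $1/9$ in \cite{BS2} and to $1/6-o(1)$ by Raghavan \cite{Ra}. By Behrend's construction \cite{Be} it cannot exceed $1/2$.

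The usual way to accommodate a coefficient of size $H$ is to narrow the Bohr sets by a power of $H$ at each stage, so that the bounds decay as $H$ grows. Our first theorem improves the exponent, and removes this decay over a long range.

\begin{theorem}\label{th-int}
Let $0<\epsilon<1/5$ and $N\geq 3$, and let $H=\max\abs{c_i}$. If $A\subseteq\{1,\ldots,N\}$ has only trivial solutions to \eqref{eq-int}, then
\[\abs{A}\ll N\exp\big(-c(\log N/\log 2H)^{1/4-\epsilon}\big).\]
If $H\leq\exp((\log N)^{3/5})$, then also
\[\abs{A}\ll N\exp\big(-c(\log N)^{1/5-\epsilon}\big).\]
Here $c>0$ and the implied constants depend only on $\epsilon$.
\end{theorem}

\subsection*{The general group case}
In a finite group no restriction on the coefficients is needed, beyond invertibility. This is our main result.

\begin{theorem}\label{th-aut}
Let $0<\epsilon<1/5$. Let $T_1,T_2,T_3$ be automorphisms of a finite abelian group $G$ with $T_1+T_2+T_3=0$. If $A\subseteq G$ has only trivial solutions to
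\begin{equation}\label{eq-aut}
T_1a_1+T_2a_2+T_3a_3=0,
\end{equation}
then $\abs{A}\ll\abs{G}\exp(-c(\log\abs{G})^{1/5-\epsilon})$, where $c>0$ and the implied constant depend only on $\epsilon$.
\end{theorem}

For example, if $p$ is a large prime, then any subset of $\bbf_p$ of density at least $\exp(-(\log p)^{1/5-\epsilon})$ contains an affine copy of \emph{every} three-element subset of $\bbf_p$.

Equation \eqref{eq-aut} was studied by Pilatte \cite{Pi}, who obtained the density bound $(\log\abs{G})^{-1-c}$ and thereby settled a conjecture of Shkredov and Solymosi. A bound of the shape $\exp(-(\log\abs{G})^{c})$, with a very small $c$, follows from the corners theorem of Jaber, Liu, Lovett, Ostuni, and Sawhney \cite{JLLOS}. The exponent in Theorem~\ref{th-aut} is larger than the one obtained in \cite{Ra} for progressions alone.

\subsection*{The local statement: Bohr sets}
Both theorems come from a counting result for subsets of Bohr sets. The terminology is recalled in Appendix~\ref{app-bohr}.

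\begin{theorem}\label{th-local}
Let $0<\epsilon\leq 1/2$, and let $G,T_1,T_2,T_3$ be as in Theorem~\ref{th-aut}. Let $B$ be a regular Bohr set of rank $d$ and width $\rho\leq 1$. Suppose that $A\subseteq G$ has density at least $\alpha>0$ on a translate of $B$, and put $L=\log(10/\alpha)$. Then \eqref{eq-aut} has at least $e^{-\Delta}\abs{G}^2$ solutions in $A$, where
\begin{equation}\label{eq-gen}
\Delta\ll_\epsilon L\,(d+L^{3+\epsilon})\big(L\log(2dL)+\log(1/\rho)\big).
\end{equation}
If each $T_i$ is multiplication by an integer of absolute value at most $H$, then one may instead take
\begin{equation}\label{eq-bdd}
\Delta\ll_\epsilon (d+L^{3+\epsilon})\big(L\log(2dLH)+\log(1/\rho)\big).
\end{equation}
\end{theorem}

When the rank is large, \eqref{eq-bdd} is close to the truth.

\begin{theorem}\label{th-grid}
Let $0<\epsilon\leq1/2$, $q\geq 3$, and $d\geq(\log q)^{3+\epsilon}$. If $A\subseteq\{1,\ldots,q\}^d$ has no non-trivial three-term progressions, then $\abs{A}\ll q^{d-c/\log 2d}$, where $c=c(\epsilon)>0$.
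\end{theorem}

Some sphere contains at least $q^{d-2}/d$ points of the grid, and spheres are free of progressions. For $d\leq q$, therefore, only the factor $\log 2d$ and the constant could be improved.

Section~\ref{sec-sketch} outlines the argument. Section~\ref{sec-key} contains two general lemmas, which are used in Section~\ref{sec-rect} to produce density increments. Section~\ref{sec-it} gives the iterative step, and Section~\ref{sec-ded} deduces the theorems.

\subsection*{Improvements}
The statement one would most like is Theorem~\ref{th-aut} with the Behrend exponent $1/2$. We have not been able to prove this, or to go past $1/4$ for progressions. The exponent $5$ arises as $3+1+1$: we collect about $L^3$ frequencies, we narrow the Bohr set about $L$ times, and each frequency acquires about $L$ images under the coefficients. The sphere example shows that the second factor cannot be avoided once we have passed to a Bohr set of large rank. We expect that lowering the first will need something other than almost-periodicity; compare the barrier in \cite[Theorem 4]{HKL}.

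\subsection*{Notational conventions}
Throughout, $G$ is a finite abelian group, and norms of functions on $G$ use counting measure. A \emph{measure} is a non-negative function on $G$ with sum $1$, and $\mu_X$ is the uniform measure on $X$. For a measure $\nu$ we define
\[M_\nu F(x)=\sum_y\nu(y)F(x+y),\]
and we abbreviate $M_{\mu_X}$ to $M_X$. These operators commute, and are contractions in every $\ell^q$ norm. We write $kX$ for the $k$-fold sumset of $X$. The notation $X\ll Y$ means $X=O(Y)$.

A Bohr set $Q$ is an \emph{$(r,w)$-refinement} of a Bohr set $P$ if its frequency set is that of $P$ together with at most $r$ further characters, and its width is at least $e^{-w}$ times that of $P$.

\section{Sketch of the argument}\label{sec-sketch}

In this informal section we treat Bohr sets as subgroups and ignore factors of $L^\epsilon$. Say that a measure has \emph{deficit} $x$ if it is at most $e^x$ times the uniform measure. Let $F$ be the indicator function of a dilate of $A$, normalised to have mean $1$.

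\smallskip\noindent\textbf{1. H\"older lifting and unbalancing.} If there are few solutions, then the method of \cite{KM} gives some $\lambda\gg1$ and measures $\beta,\xi$, of deficits $\ell=O(L^2)$ and $O(\lambda)$, such that $F$ has average at least $e^\lambda$ over $\beta*\xi$. We call such a pair a \emph{rectangle}.

\smallskip\noindent\textbf{2. Splitting.} Suppose that $F\leq e^t$. Using dependent random choice we replace $\beta$ by a convolution $\beta'*\sigma_1*\cdots*\sigma_R$, where $R$ is a large constant. The measure $\beta'$ has deficit $O(\ell)$, and each $\sigma_i$ has deficit $O(\ell t/\lambda)$.

\smallskip\noindent\textbf{3. Almost-periodicity.} A convolution of one measure of deficit $x$ with $R$ measures of deficit $y$ is almost-periodic along a Bohr set of rank $x^{1+\epsilon}y$. After another use of dependent random choice we apply this with $x\approx\lambda$ and $y\approx\ell t/\lambda$. We obtain a Bohr set $Q$ of rank $\ell t$ such that an average of translates of $M_QF$ still has a rectangle.

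\smallskip\noindent\textbf{4. Density increment.} If the supremum of this new function is much smaller than $e^t$, then we repeat Steps 2 and 3 with a smaller $t$. We end with a density increment $e^s$, for some $s\gg1$, which costs only $s\ell$ in rank. The values of $s$ add up to at most $L$, so the whole iteration needs about $L^3$ frequencies.

\smallskip\noindent\textbf{5. The coefficients.} We may assume that the coefficients are $I$, $S$, and $-I-S$. As in \cite{Pi}, the fact that these commute prevents the frequency set from growing exponentially. We keep its growth linear by using only the characters $\gamma S^k$.

\smallskip
Repeated dependent random choice, or sifting, is also used in \cite{Ra}. Step 3 starts from the sampling argument of Croot and Sisask \cite{CS} and ends with the Fourier argument of Sanders \cite{Sa}. The idea of multiplying the sampling errors of several factors is due to Hosseini, Kelley, and Lovett \cite{HKL}, whose use of it depends on bounded characteristic. We use it to bound a difference of high order, and then descend to the first difference by the proof of Marchaud's inequality (see \cite[Chapter 2]{DL}).

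\section{The key new lemmas}\label{sec-key}

\subsection{Dependent random choice with unequal costs}
This is a version of the sifting lemma of \cite{KM} with several factors. The point is that the bound for $z_0'$ does not involve $y$.

\begin{lemma}\label{lem-sift}
Let $R,m\geq1$ be integers, $x,y,\ell\geq0$, $\delta>0$, and $\theta\geq1$. Let $a,z_0,\ldots,z_R$ be independent random variables with finite ranges. Let $f_0,\ldots,f_R$ be non-negative functions such that, everywhere,
\[f_0(a,z_0)\leq e^x,\qquad f_i(a,z_i)\leq e^y\quad(i\geq1),\qquad \E_a\prod_{i=1}^Rf_i(a,z_i)\leq e^x.\]
Put $w(z)=\E_a\prod_{i=0}^Rf_i(a,z_i)$, and suppose that $\E_z w(z)^m\geq e^{-\ell}\theta^m$. Then there are independent random variables $z_0',\ldots,z_R'$ with
\[\bbp\big(w(z')<e^{-\delta}\theta\big)\leq 2e^{\ell-\delta m}.\]
The law of $z_0'$ is at most $4(R+1)e^{\ell+2mx}$ times that of $z_0$, and for $i\geq 1$ the law of $z_i'$ is at most $4(R+1)e^{\ell+m(x+Ry)}$ times that of $z_i$.
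\end{lemma}

\begin{proof}
Let $\mathbf a=(a_1,\ldots,a_m)$ consist of independent copies of $a$. Put $\phi_i(z_i)=\prod_kf_i(a_k,z_i)$ and $\bar\phi_i=\E_{z_i}\phi_i$, so that
\[W:=\E_zw(z)^m=\E_{\mathbf a}\prod_{i=0}^R\bar\phi_i\geq e^{-\ell}.\]
Choose $\mathbf a$ from its law reweighted by $W^{-1}\prod\bar\phi_i$. Given $\mathbf a$, choose the $z_i'$ independently, with the law of $z_i$ reweighted by $\phi_i/\bar\phi_i$. Unconditionally $z'$ has density $w^m/W$ with respect to $z$, so $w(z')<e^{-\delta}\theta$ with probability at most $e^{\ell-\delta m}$. By Markov's inequality, the conditional probability given $\mathbf a$ is at most twice this for a set of $\mathbf a$ of probability at least $1/2$.

Under the original law of $\mathbf a$ we have $\E\prod_{i\geq1}\bar\phi_i\leq e^{mx}$. Under the new law, therefore, $\bbp(\bar\phi_0<\kappa)\leq\kappa e^{\ell+mx}$ for every $\kappa>0$. The pointwise bounds similarly give $\bbp(\bar\phi_i<\kappa)\leq\kappa e^{\ell+m(x+(R-1)y)}$ for $i\geq1$. For each $i$ choose $\kappa$ to make the bound equal to $1/(4(R+1))$. Some $\mathbf a$ avoids all of the bad events, and the lemma follows since $\phi_0\leq e^{mx}$ and $\phi_i\leq e^{my}$.
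\end{proof}

\subsection{Almost-periodicity for long convolutions}

\begin{lemma}\label{lem-ap}
For every $\epsilon\in(0,1)$ there is an integer $R=R(\epsilon)\geq 2$ such that the following holds for all $\delta\in(0,1)$ and $x,y\geq1$. Let $P$ be a Bohr set of rank $d$, let $S\subseteq G$, and let $\nu_0,\ldots,\nu_R$ be measures with
\[\norm{\nu_0}_\infty\abs{S}\leq e^x\quad\text{and}\quad\norm{\nu_j}_\infty\abs{\supp\nu_j+P}\leq e^y\quad(1\leq j\leq R).\]
Put $\Phi=M_{\nu_0}\cdots M_{\nu_R}1_S$. Then there is a regular $(O(x^{1+\epsilon}y),O(x\log 2dy))$-refinement $Q$ of $P$ such that
\[\abs{\Phi(v)-\Phi(0)}\leq\delta\quad\text{for all }v\in Q.\]
The implied constants depend only on $\epsilon$ and $\delta$.
\end{lemma}

\begin{proof}
We may assume that $S$ is non-empty. Let $R\geq16/\epsilon$ be even. Put
\[q=2x,\qquad k=\lceil\log_2(C_1x)\rceil,\qquad m=\lceil C_2x^{1+\epsilon/2}\rceil,\]
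where first $C_1$ and then $C_2$ will be chosen large. Write $h=M_{\nu_1}\cdots M_{\nu_R}1_S$, so that $\norm{h}_q\leq\abs{S}^{1/q}$.

\emph{Sampling.} For $a\in G^m$ let $M_af(p)=\frac1m\sum_{l}f(p+a_l)$. If the entries of $a$ are drawn independently from a measure $\nu$, then the Marcinkiewicz--Zygmund inequality, summed over $p$ as in \cite{CS}, gives
\[\E_a\norm{(M_a-M_\nu)f}_q\leq C\sqrt{q/m}\,\norm{f}_q\]
for every $f$, with $C$ absolute. For $0\leq i\leq k$ and $1\leq j\leq R$ draw $a_{ij}\in G^m$ from $\nu_j^{\otimes m}$, all independently. Call the array $\mathbf a=(a_{ij})$ \emph{good} if, for every $i$ and every $J\subseteq\{1,\ldots,R\}$ of size $R/2$,
\[\Big\lVert\prod_{j\in J}(M_{a_{ij}}-M_{\nu_j})1_S\Big\rVert_q\leq\eta\abs{S}^{1/q},\quad\text{where }\eta=2^{R+1}(k+1)(C\sqrt{q/m})^{R/2}.\]
Applying the sampling estimate one factor at a time, and then Markov's inequality, we see that $\mathbf a$ is good with probability at least $1/2$. Hence at least $\frac12\prod_j\norm{\nu_j}_\infty^{-m(k+1)}$ arrays in the support are good.

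Let $P'=P_\kappa$ be regular, with $2^{-k-1}\leq\kappa\leq2^{-k}$. For $z\in G$ let $\mathbf a+z$ be the array obtained by adding $2^iz$ to every entry of each $a_{ij}$. If $z\in P'$, then the entries with index $j$ lie in $\supp\nu_j+P$. By the pigeonhole principle there is an array $\mathbf s$ such that $Z=\{z\in P':\mathbf s-z\text{ is good}\}$ satisfies
\begin{equation}\label{eq-Z}
\abs{Z}\geq\tfrac12e^{-yRm(k+1)}\abs{P'}\geq e^{-O(x^{1+\epsilon}y)}\abs{P'}.
\end{equation}

\emph{Differences of order $R$.} Fix $z\in Z-Z$, so that there are good arrays $\mathbf a$ and $\mathbf a'=\mathbf a+z$. Let $\tau_if(p)=f(p+2^iz)$, and put
\[\omega_r(i)=\abs{S}^{-1/q}\norm{(\tau_i-1)^rh}_q\leq2^r.\]
Since $M_{a'_{ij}}=\tau_iM_{a_{ij}}$, we have
\[(\tau_i-1)M_{\nu_j}=(M_{a'_{ij}}-M_{\nu_j})-\tau_i(M_{a_{ij}}-M_{\nu_j}).\]
Multiply these identities over $j$ and expand. Each of the $2^R$ terms has at least $R/2$ factors coming from the same array, and every factor has operator norm at most $2$. As the factors commute, $\omega_R(i)\leq4^R\eta$ for $0\leq i\leq k$.

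\emph{Descent to order $1$.} The identity
\[2^r(\tau-1)^r=(\tau^2-1)^r-(\tau-1)^{r+1}\sum_{l=0}^{r-1}2^{r-1-l}(\tau+1)^l\]
gives $\omega_r(i)\leq2^{-r}\omega_r(i+1)+\frac r2\omega_{r+1}(i)$. Iterating in $i$,
\[\omega_r(i)\leq2^{r(i-k)+r}+\frac r2\sum_{l=0}^{k-i-1}2^{-rl}\omega_{r+1}(i+l).\]
Downward induction on $r$ now shows that $\omega_r(i)\ll_R\eta+2^{r(i-k)}$ for $1\leq r\leq R$ and $0\leq i\leq k$. In particular $\omega_1(0)\ll_R\eta+2^{-k}$. By H\"older's inequality,
\[\norm{\Phi(\cdot+z)-\Phi}_\infty\leq(\norm{\nu_0}_\infty\abs{S})^{1/q}\omega_1(0)\ll_R\eta+2^{-k}.\]
Let $n=\lceil x+\log(16/\delta)\rceil$. Since $\eta\ll_R(k+1)C_2^{-R/4}x^{-2}$, we can choose $C_1$ and $C_2$ so that the left-hand side is at most $\delta/(4n)$ for every $z\in Z-Z$.

\emph{Passing to a Bohr set.} Let $\pi$ be the law of a sum of $n$ independent differences of two uniform elements of $Z$. Then $\norm{M_\pi\Phi-\Phi}_\infty\leq\delta/4$. Write $\Phi=\sum_\gamma c_\gamma\gamma$. By the Cauchy--Schwarz inequality and Parseval's identity, $\sum\abs{c_\gamma}\leq\norm{\nu_0}_2\norm{1_S}_2\leq e^{x/2}$. Apply Lemma~\ref{lem-chang} to $Z\subseteq P'$ with accuracy $\delta e^{-x}/4$, and let $Q$ be a regular dilate of the resulting Bohr set. By \eqref{eq-Z} this is a refinement of the required kind. For $v\in Q$,
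\[\abs{M_\pi\Phi(v)-M_\pi\Phi(0)}\leq\sum_\gamma\abs{c_\gamma}\,\abs{\E_{z\in Z}\gamma(z)}^{2n}\abs{\gamma(v)-1}\leq e^{x/2}\big(\tfrac14\delta e^{-x}+2\cdot4^{-n}\big)\leq\frac\delta2,\]
and the lemma follows.
\end{proof}

\section{From rectangles to Bohr sets}\label{sec-rect}

This section carries out Steps 2, 3, and 4. Fix $0<\epsilon\leq1/2$, and let $R=R(\epsilon^2)$ be given by Lemma~\ref{lem-ap}. Given a regular Bohr set $P_0$ of rank $d$, choose regular Bohr sets $P_1,P_2,\ldots$, where $P_{j+1}$ is the dilate of $P_j$ by a factor in $[\frac12,1]\cdot10^{-6}/((R+2)d)$. (Integer subscripts on $P$ always refer to this chain.) By regularity,
\begin{equation}\label{eq-chain}
(R+2)P_{j+1}\subseteq P_j\quad\text{and}\quad\abs{P_j+(R+2)P_{j+1}}\leq1.0001\abs{P_j}.
\end{equation}
The \emph{deficit} of a measure $\nu$ at level $j$ is
\[\df_j(\nu)=\log\big(\norm{\nu}_\infty\abs{\supp\nu+P_j}\big).\]
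It is invariant under translation and non-increasing in $j$. If $\nu\leq e^x\mu_{P_j}$, then $\df_{j+1}(\nu)\leq x+1$.

\begin{definition}
A function $F:G\to[0,\infty)$ is \emph{tame} if $\norm{M_{P_j}F}_\infty\leq e^j$ for all $j\geq1$. Let $\ell\geq 1$, $D\geq3$, and $\lambda\geq1/D$. An \emph{$(\ell,D,\lambda)$-rectangle} for $F$ is a pair of measures $\beta,\xi$ such that, for some $0\leq j\leq D\lambda$,
\[\df_j(\beta)\leq\ell,\qquad\df_j(\xi)\leq D\lambda,\qquad M_\beta M_\xi F(0)\geq e^\lambda.\]
\end{definition}

If $F$ is tame then so is $M_\nu F$ for any measure $\nu$. The existence of a rectangle forces $\lambda\leq\log\norm{F}_\infty$. We will use the following averaging argument twice.

\begin{lemma}\label{lem-avg}
Let $w:G\to[0,\infty)$ and $m\geq1$, and suppose that $\df_j(\nu)\leq\ell$ and $M_\nu w(0)\geq\theta\geq0$. If $z$ is a random variable with values in $P_j$, then $\E\,w(c+z)^m\geq e^{-\ell}\theta^m$ for some $c\in G$.
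\end{lemma}

\begin{proof}
By Jensen's inequality,
\[\sum_{c\in\supp\nu+P_j}\E\,w(c+z)^m\geq\sum_{p\in\supp\nu}w(p)^m\geq\theta^m/\norm{\nu}_\infty.\qedhere\]
\end{proof}

The next lemma splits off one of the factors in Step 2.

\begin{lemma}\label{lem-split}
Let $F$ be tame with $F\leq e^t$. Suppose that $\df_j(\beta)\leq\ell$, that $\max(\df_j(\xi),j+1)\leq x$, and that $M_\beta M_\xi F(0)\geq\theta\geq1$. For any integer $m\geq1$ and $\delta>0$ there are measures $\beta'$ and $\sigma$, with $\sigma$ supported on $P_{j+1}$, such that
\[\df_{j+2}(\beta')\leq\ell+2mx+4,\qquad\df_{j+2}(\sigma)\leq\ell+m(x+t)+4,\]
and $M_{\beta'}M_\xi M_\sigma F(0)\geq(1-2e^{\ell-\delta m})e^{-\delta}\theta$.
\end{lemma}

\begin{proof}
Let $w=M_\xi F$, and let $z_0,z_1$ be independent and uniform on $P_{j+1}$. Lemma~\ref{lem-avg} gives $c$ with $\E\,w(c+z_0+z_1)^m\geq e^{-\ell}\theta^m$. Put $X=\supp\xi+P_{j+1}$ and $\Omega=\supp\xi+P_j$. For $a$ uniform on $\Omega$ we have $w(c+z_0+z_1)=\E_af_0f_1$, where
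\[f_0(a,z_0)=\abs{\Omega}\xi(a-z_0)\leq e^x,\qquad f_1(a,z_1)=1_X(a)F(c+a+z_1)\leq e^t.\]
Since $X+P_{j+1}\subseteq\Omega$ and $F$ is tame,
\[\E_af_1(a,z_1)\leq\E_aM_{P_{j+1}}F(c+a+z_1)\leq e^{j+1}\leq e^x.\]
Apply Lemma~\ref{lem-sift} with its parameter $R$ equal to $1$, and let $\beta'$ and $\sigma$ be the laws of $c+z_0'$ and $z_1'$.
\end{proof}

We now show that a rectangle survives averaging over a Bohr set.

\begin{proposition}\label{prop-round}
Let $F$ be a tame function with an $(\ell,D,\lambda)$-rectangle, and suppose that $t=\log\norm{F}_\infty\leq\ell$. Then there are a measure $\pi$, a number $\lambda'$, and a regular
\[\big(O(\ell t^{1+2\epsilon^2}),\,O(\lambda'\log2d\ell)\big)\text{-refinement }Q\text{ of }P_0\]
such that $M_QM_\pi F$ has an $(\ell',D',\lambda')$-rectangle with $\ell\leq\ell'\ll t^{\epsilon^2}\ell$. The number $D'$ and the implied constants depend only on $D$ and $\epsilon$.
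\end{proposition}

\begin{proof}
All constants may depend on $D$ and $\epsilon$. Note that $1\ll\lambda\leq t\leq\ell$.

\emph{Splitting.} Let $\beta,\xi$ be the rectangle, at level $j$, and put $J=j+2R$. We apply Lemma~\ref{lem-split} $R$ times, at the levels $j,j+2,\ldots,J-2$. After each application we replace $\beta$ by $\beta'$ and the function by its average over $\sigma$. We take $x=D\lambda+2R$ and $\delta=\lambda/(20R)$, and each time choose $m=O(\ell/\lambda)$ so that the loss in the lower bound is a factor of at most $e^{2\delta}$. This produces measures $\beta',\sigma_1,\ldots,\sigma_R$, the $\sigma_i$ being supported on $P_{j+1}$, with
\[\df_J(\beta')\leq C_0\ell\quad\text{and}\quad\df_J(\sigma_i)\ll\ell t/\lambda,\]
where $C_0=C_0(D,\epsilon)\geq2$. Writing $g=M_{\beta'}F$ and $\omega=\xi*\sigma_1*\cdots*\sigma_R$, we have $M_\omega g(0)\geq e^{0.9\lambda}$. By \eqref{eq-chain}, $\df_J(\omega)\leq\df_j(\xi)\leq D\lambda$.

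\emph{Truncation.} Let $K\geq\max(C_0^{1/\epsilon^2},(2R+1)D)$ be a large constant. Suppose that $\omega(\{g>e^u\})>e^{-2u}$ for some $u\geq K\lambda$. Conditioning $\omega$ on this set gives a measure of deficit at most $D\lambda+2u\leq3u$ at level $J\leq u$. Together with $\beta'$ it forms a $(C_0\ell,D,u)$-rectangle for $F$.

We exclude this by choosing the rectangle well at the outset. Let $n\geq0$ be maximal such that $F$ has a $(C_0^n\ell,D,\lambda_n)$-rectangle with $\lambda_n\geq K^n/D$. Since $\lambda_n\leq t$, we have $C_0^n\leq(Dt)^{\epsilon^2}$. We carry out the splitting for this rectangle, and from now on write $\lambda=\lambda_n$ and $\ell'=C_0^{n+1}\ell$. By maximality, $\omega(\{g>e^u\})\leq e^{-2u}$ for all $u\geq K\lambda$. Hence $g_0=\min(g,e^{K\lambda})$ satisfies
\[M_\omega g_0(0)\geq e^{0.9\lambda}-\int_{e^{K\lambda}}^\infty\frac{ds}{s^2}\geq e^{0.8\lambda},\]
provided $K$ is large enough in terms of $D$.

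\emph{Sifting again.} Let $w=M_{\sigma_1}\cdots M_{\sigma_R}g_0$, so that $M_\xi w(0)\geq e^{0.8\lambda}$. Take $z_0$ uniform on $P_{J+1}$ and $z_1,\ldots,z_R$ uniform on $P_{J+2}$, independently. Put $\delta_1=1/(100D)$, and choose an integer $m=O(1)$ with $2e^{D\lambda-m\lambda/10}\leq\delta_1$. Lemma~\ref{lem-avg} gives $c$ with
\[\E\,w(c+z_0+\cdots+z_R)^m\geq e^{-D\lambda}e^{0.8\lambda m}.\]
Let $a_1,\ldots,a_R$ be independent, with $a_i$ uniform on $\Omega_i=\supp\sigma_i+P_J$. Then
\[w(c+z_0+\cdots+z_R)=\E_a\,g_0(c+z_0+a_1+\cdots+a_R)\prod_{i=1}^R\abs{\Omega_i}\sigma_i(a_i-z_i).\]
The first factor is at most $e^{K\lambda}$. Each of the others is at most $e^{O(\ell't/\lambda)}$, and their product has mean $1$ in $a$. Lemma~\ref{lem-sift}, with $\delta=\lambda/10$, therefore gives measures
\[\nu_0\leq e^{O(\lambda)}\mu_{P_{J+1}}\quad\text{and}\quad\nu_i\leq e^{O(\ell't/\lambda)}\mu_{P_{J+2}}\quad(1\leq i\leq R)\]
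such that $M_{\nu_0}\cdots M_{\nu_R}1_S(0)\geq1-\delta_1$, where
\[S=\{p\in P_{J+1}+RP_{J+2}:w(c+p)\geq e^{0.7\lambda}\}.\]

\emph{Almost-periodicity.} By \eqref{eq-chain} we may apply Lemma~\ref{lem-ap} with $\epsilon^2$ in place of $\epsilon$, with $P=P_{J+3}$ and $\delta=\delta_1$, and with $x=O(\lambda)$ and $y=O(\ell't/\lambda)$. The number of new frequencies in the resulting Bohr set $Q$ is
\[O(\lambda^{\epsilon^2}\ell't)=O(\ell t^{1+2\epsilon^2}).\]
Since $J\ll\lambda$ and $y\ll\ell^3$, its width is at least $(2d\ell)^{-O(\lambda)}$ times that of $P_0$. Furthermore,
\[M_QM_{\nu_0}\cdots M_{\nu_R}w(c)\geq(1-2\delta_1)e^{0.7\lambda}\geq e^{\lambda/2}.\]
Let $\pi=\sigma_1*\cdots*\sigma_R*\nu_1*\cdots*\nu_R$ and $\lambda'=\lambda/2$. As $g_0\leq M_{\beta'}F$, the measure $\beta'$ and the translate of $\nu_0$ by $c$ form the required rectangle for $M_QM_\pi F$, at level $J+2$.
\end{proof}

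Repeating this gives an increment whose cost in rank is proportional to its logarithm.

\begin{corollary}\label{cor-inc}
Let $2\leq L\leq\ell$, and let $F\leq e^L$ be a tame function with an $(\ell,D,\lambda)$-rectangle. Then there are $s\gg1$ and a regular $(O(s\ell L^{4\epsilon}),O(s\log2d\ell))$-refinement $Q$ of $P_0$ such that $\norm{M_QF}_\infty\geq e^s$. The implied constants depend only on $D$ and $\epsilon$.
\end{corollary}

\begin{proof}
Let $n=\lceil1/\epsilon\rceil$. Starting from $F_0=F$, apply Proposition~\ref{prop-round} $n$ times. We obtain tame functions $F_{i+1}=M_{Q_i}M_{\pi_i}F_i$, where $F_i$ has an $(\ell_i,D_i,\lambda_i)$-rectangle with $D_i\ll1$ and $\ell\leq\ell_i\ll\ell L^{2\epsilon}$. The numbers $t_i=\log\norm{F_i}_\infty$ satisfy $1\ll\lambda_i\leq t_i\leq L$. Hence $t_i\ll L^{\epsilon}t_{i+1}$ for some $i<n$.

Take $s=t_{i+1}$ and $Q=Q_i$. The function $F_{i+1}$ is an average of translates of $M_QF$, so $\norm{M_QF}_\infty\geq e^s$. The number of new frequencies is $O(\ell_it_i^{1+2\epsilon^2})=O(s\ell L^{4\epsilon})$, and the bound on the width follows from $\lambda_{i+1}\leq s$.
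\end{proof}

\section{The iterative step}\label{sec-it}

We keep the chain $P_0,P_1,\ldots$ of Section~\ref{sec-rect}. The following lemma is Step 1. Its proof is the argument of \cite{KM}, in the bipartite form used by Kelley, Lovett, and Meka \cite{KLM}. We give the details because the versions in \cite{BS1} narrow the Bohr set by a factor of $\alpha$, which we cannot afford.

\begin{lemma}\label{lem-km}
Let $10e^{-L}\leq\alpha\leq1$, let $A_1,A_2,A_3\subseteq G$, and put $F_i=\alpha^{-1}1_{A_i}$. Suppose that $M_{P_1}F_3(0)\geq0.99$ and that
\[M_{P_0}F_i(0)\geq0.99\quad\text{and}\quad\norm{M_{P_1}F_i}_\infty\leq1.001\quad\text{for }i=1,2.\]
Then either
\begin{enumerate}
\item $a_1+a_2+a_3=0$ has at least $\frac1{10}\alpha^3\abs{P_0}\abs{P_1}$ solutions with $a_i\in A_i$, or
\item one of $F_1,F_2$ has an $(O(L^2),1100,\lambda)$-rectangle for some $\lambda$.
\end{enumerate}
\end{lemma}

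\begin{proof}
Let $a,u,v$ be independent and uniform on $\Omega=P_0+2P_1$, on $P_1+P_2$, and on $P_2$ respectively. Write $\langle\cdot,\cdot\rangle$ for the inner product given by averaging over $a$. Put $f_u(a)=F_1(a+u)-1$ and $g_v(a)=F_2(v-a)-1$. Both $\Omega+u$ and $v-\Omega$ contain $P_0$, so by \eqref{eq-chain} every $f_u$ and every $g_v$ has mean at least $-0.011$.

Suppose that (1) fails. Then at least $0.79\alpha\abs{P_1}$ elements of $(-A_3)\cap P_1$ have fewer than $\frac12\alpha^2\abs{P_0}$ representations as $a_1+a_2$. With probability at least $\alpha/2$ the sum $u+v$ is such an element, and then
\[\langle f_u,g_v\rangle\leq\tfrac12-1+0.022\leq-\tfrac25.\]
Thus $\E\langle f_u,g_v\rangle^p\geq5^{-p}$, where $p=2\lceil L\rceil+10^4$. Expanding the power and applying the Cauchy--Schwarz inequality in the $p$ copies of $a$ gives
\[\big(\E\langle f_u,g_v\rangle^p\big)^2\leq\E\langle f_u,f_{u'}\rangle^p\cdot\E\langle g_v,g_{v'}\rangle^p,\]
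where $u',v'$ are independent copies of $u,v$. We suppose that $X=\langle f_u,f_{u'}\rangle$ satisfies $\E X^p\geq5^{-p}$. The other case is handled in the same way, since $\Omega$ is symmetric.

The same expansion shows that every moment of $X$ is non-negative. With the odd integer $m=10p+1$, we therefore have
\[\E\max(1+X,0)^m\geq\E(1+X)^m\geq\binom mp5^{-p}\geq2^p\geq1.07^m.\]
The non-negative function $w(u,u')=\E_aF_1(a+u)F_1(a+u')$ is at least $X+0.978$, and so $\E w^m\geq1.04^m$ by the triangle inequality in $L^m$. Apply Lemma~\ref{lem-sift} to these two factors, with $x=y=L$, $\ell=0$, and $\delta=0.005$. We obtain measures $\beta,\beta'$, each of deficit $O(L^2)$ at level $3$, with
\[\E_aM_\beta F_1(a)\,M_{\beta'}F_1(a)\geq1.03.\]
By the Cauchy--Schwarz inequality we may assume that $h=M_\beta F_1$ has $\E_ah(a)^2\geq1.03$.

On the other hand, $\E_ah(a)\leq\norm{M_{P_1}F_1}_\infty\abs{\Omega+P_1}/\abs{\Omega}\leq1.002$, and hence
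\[1.03\leq1.002e^{0.01}+\sum_{k\geq1}e^{(k+1)/50}\,\bbp\big(h(a)>e^{k/100}\big).\]
So for some $k\geq1$ the probability here exceeds $e^{-10k}$. Put $\lambda=k/100$, and let $\xi$ be uniform on $\{a\in\Omega:h(a)>e^\lambda\}$. Then $\df_3(\xi)\leq10k+1\leq1100\lambda$, and $\beta,\xi$ is the required rectangle.
\end{proof}

\begin{proposition}\label{prop-it}
Let $0<\epsilon\leq1/2$. Let $B$ be a regular Bohr set, and let $P$ be a Bohr set of rank $d$ such that $T_i^{-1}P\subseteq B_\kappa$ for $i=1,2,3$, where $\kappa=10^{-6}/\rk(B)$. Suppose that $\alpha=\norm{M_B1_A}_\infty\geq10e^{-L}$. Then either
\begin{enumerate}
\item \eqref{eq-aut} has at least $\alpha^3(2d)^{-O(d)}\abs{P}^2$ solutions in $A$, or
\item there are $i$, $s\gg1$, and a regular $(O(sL^{2+\epsilon}),O(s\log2dL))$-refinement $Q$ of $P$ such that $\norm{M_{T_i^{-1}Q}1_A}_\infty\geq e^s\alpha$.
\end{enumerate}
The implied constants depend only on $\epsilon$.
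\end{proposition}

\begin{proof}
Let $P_0$ be a regular dilate of $P$ by a factor in $[\frac12,1]$, and form the chain of Section~\ref{sec-rect} with $\epsilon/4$ in place of $\epsilon$. Put $F_i=\alpha^{-1}1_{T_iA}$, so that
\[\norm{M_QF_i}_\infty=\alpha^{-1}\norm{M_{T_i^{-1}Q}1_A}_\infty\]
for any $Q$. If $\norm{M_{P_j}F_i}_\infty>e^j$ for some $i$ and $j\geq1$, then (2) holds with $Q=P_j$ and $s=j$. So we may assume that each $F_i$ is tame. Likewise we may assume that $\norm{M_{P_j}F_i}_\infty\leq1.001$ for $j=0,1$.

Let $A$ have density $\alpha$ on $x_0+B$, and let $Y$ be any of $T_1^{-1}P_0$, $T_2^{-1}P_0$, and $T_3^{-1}P_1$. Since $Y\subseteq B_\kappa$, the average of $M_Y1_A$ over $x_0+B_{1+\kappa}$ is at least $\alpha/1.0001$. Also $M_Y1_A\leq1.001\alpha$ everywhere. Adding the three averages, we find a point $x$ at which all three functions are at least $0.99\alpha$.

Apply Lemma~\ref{lem-km} to the sets $A_i=T_i(A-x)$. As $T_1+T_2+T_3=0$, its first alternative gives (1), by Lemma~\ref{lem-bohr}. Its second alternative gives (2), by Corollary~\ref{cor-inc}.
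\end{proof}

\section{Deduction of Theorems~\ref{th-local}, \ref{th-aut}, \ref{th-int} and \ref{th-grid}}\label{sec-ded}

\begin{proof}[Proof of Theorem~\ref{th-local}]
We apply Proposition~\ref{prop-it} repeatedly with a fixed value of $L$, replacing $B$ by $T_i^{-1}Q$ whenever (2) occurs. Densities are at most $1$, so the values of $s$ add up to at most $L$, and (1) occurs after $O(L)$ steps. In total $O(L^{3+\epsilon})$ new frequencies are introduced. It remains to choose $P$ at each step and to follow the rank and the width.

Suppose first that the $T_i$ are integers of absolute value at most $H$. Let $P$ be the image of $B_{\kappa/H^2}$ under $T_1T_2T_3$, which has the same rank as $B$ and satisfies $T_i^{-1}P\subseteq B_\kappa$. All ranks in the iteration are then $O(d+L^{3+\epsilon})$, and all widths are at least $\rho(2dLH)^{-O(L)}$. Alternative (1) and Lemma~\ref{lem-bohr} give \eqref{eq-bdd}.

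In general, applying $T_1^{-1}$ to \eqref{eq-aut} does not change its solutions. So we may assume that $T_1=I$, $T_2=S$, and $T_3=-I-S$. These automorphisms commute. If the current Bohr set is $B=\Bohr_{\rho'}(\Gamma)$, let
\[B^*=\Bohr_{\kappa\rho'/2}(\Gamma\cup\Gamma S\cup\Gamma S^2)\quad\text{and}\quad P=T_2T_3B^*.\]
The sets $T_i^{-1}P$ are the images of $B^*$ under $-S-S^2$, under $-I-S$, and under $S$. By the triangle inequality each is contained in $B_\kappa$, as required.

We claim that after $k$ steps the frequency set lies in
\[\{\gamma S^l:\gamma\in\Lambda_k,\ 0\leq l\leq2k\},\]
where $\abs{\Lambda_k}$ is at most $d$ plus the number of new frequencies introduced so far. Passing from $B$ to $B^*$ increases the range of $l$ by $2$. Taking the image under an automorphism $U$ that commutes with $S$ replaces $\Lambda_k$ by $\Lambda_kU^{-1}$. Passing to a refinement adds the new frequencies to this set. The claim follows by induction.

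All ranks are therefore $O(L(d+L^{3+\epsilon}))$, and all widths are at least $\rho(2dL)^{-O(L)}$. Alternative (1) and Lemma~\ref{lem-bohr} now give \eqref{eq-gen}.
\end{proof}

\subsection{Finite abelian groups}

\begin{proof}[Proof of Theorem~\ref{th-aut}]
The group $G$ is a regular Bohr set of rank $1$ and width $1$, with the trivial character as its frequency. There are at most $\abs{G}$ trivial solutions. For non-empty $A$, \eqref{eq-gen} therefore gives $\log\abs{G}\ll L^{5+\epsilon}\log 2L$, where $L=\log(10\abs{G}/\abs{A})$.
\end{proof}

\subsection{The integers}

\begin{proof}[Proof of Theorem~\ref{th-int}]
Assume that $A$ is non-empty, and work in $\bbz/p\bbz$ for a prime $3HN<p\leq6HN$. The $c_i$ are invertible, and $A$ has at most $N$ solutions modulo $p$. Hence $\Delta\geq\log N$ in Theorem~\ref{th-local}. If a Bohr set $B$ lies in $[-N,N]$, then $A$ has density at least $\alpha=\abs{A}/(3N)$ on some translate of it.

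For the first bound take the single frequency $x\mapsto e^{2\pi ix/p}$, with a regular width between $1/(4H)$ and $1/(2H)$. This Bohr set lies in $[-N,N]$, and \eqref{eq-bdd} gives $\log N\ll L^{4+2\epsilon}\log2H$.

For the second, put $k=\lceil\log_2H\rceil$ and take the frequencies $x\mapsto e^{2\pi i2^lx/p}$ for $0\leq l\leq k$, with a regular width between $1/2$ and $1$. If $x\in B$, then every $2^lx/p$ is within $1/6$ of an integer. This forces $x/p$ to be within $2^{-k}/6$ of an integer, so $B\subseteq[-N,N]$. The rank is $O((\log N)^{3/5})$ and $L\ll\log N$, so \eqref{eq-gen} gives
\[\log N\ll L^2\big((\log N)^{3/5}+L^{3+\epsilon}\big)\log\log 3N.\]
It follows that $L\gg(\log N)^{1/5-\epsilon}$.
\end{proof}

\subsection{Grids of high dimension}

\begin{proof}[Proof of Theorem~\ref{th-grid}]
Embed the grid in $G=(\bbz/(2q+1)\bbz)^d$, which creates no new progressions. Let $B$ be a regular Bohr set on the $d$ coordinate characters, with width between $1/(2d)$ and $1/d$. Its elements have coordinates of size at most $q/d$, so $\abs{A+B}\leq e^2q^d$. Hence $A$, which we may assume non-empty, has density at least $\alpha=\abs{A}/(e^2q^d)$ on a translate of $B$.

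If $L\geq\log q$ we are done. Otherwise $L^{3+\epsilon}\leq d$, and \eqref{eq-bdd} gives
\[d\log q\leq\log\abs{G}\ll dL\log2d.\qedhere\]
\end{proof}

\appendix

\section{Bohr sets}\label{app-bohr}

For a non-empty set $\Gamma$ of characters of $G$ and $\rho>0$, the \emph{Bohr set} with frequency set $\Gamma$ and width $\rho$ is
\[B=\Bohr_\rho(\Gamma)=\{x\in G:\abs{1-\gamma(x)}\leq\rho\text{ for all }\gamma\in\Gamma\}.\]
We regard $\Gamma$ and $\rho$ as part of the data. The \emph{rank} is $\rk(B)=\abs{\Gamma}$, and the \emph{dilate} $B_\kappa$ is $\Bohr_{\kappa\rho}(\Gamma)$. Bohr sets are symmetric, and $B_\kappa+B_{\kappa'}\subseteq B_{\kappa+\kappa'}$. Following Bourgain \cite{Bo}, a Bohr set of rank $d$ is called \emph{regular} if
\[(1-100d\abs{\kappa})\abs{B}\leq\abs{B_{1+\kappa}}\leq(1+100d\abs{\kappa})\abs{B}\quad\text{whenever }\abs{\kappa}\leq1/(100d).\]
If $U$ is an automorphism, then $UB=\Bohr_\rho(\Gamma U^{-1})$. This has the same rank and width as $B$, and is regular if $B$ is.

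The first lemma is standard; see \cite[Chapter 4]{TV} or the appendix of \cite{BS1}.

\begin{lemma}\label{lem-bohr}
Let $B$ be a Bohr set of rank $d$ and width $\rho\leq2$. Then $B_\kappa$ is regular for some $\kappa\in[\frac12,1]$. For every $\kappa\in(0,1]$ we have $\abs{B_\kappa}\geq(\kappa/4)^d\abs{B}$, and in particular $\abs{B}\geq(\rho/8)^d\abs{G}$.
\end{lemma}

The second is Sanders's local form of Chang's lemma; see \cite[Proposition 5.3]{SS}.

\begin{lemma}\label{lem-chang}
Let $B$ be a regular Bohr set of rank $d$, let $Z\subseteq B$ be non-empty, and put $r=\log(2\abs{B}/\abs{Z})$. For any accuracy $\eta\in(0,1]$ there is an $(O(r),O(\log(2dr/\eta)))$-refinement $Q$ of $B$ such that $\abs{1-\gamma(v)}\leq\eta$ whenever $v\in Q$ and $\abs{\E_{z\in Z}\gamma(z)}\geq1/2$.
\end{lemma}

\end{document}
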